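# Semi-Streaming Matching under Vertex Arrivals: The Optimal Ratio is 0.526…

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the optimal single-pass semi-streaming approximation ratio for maximum matching when vertices arrive one at a time, each with its edges to earlier vertices. The answer is $\Gamma=0.5261\ldots$, the constant of the fractional online algorithm of Wang and Wong. No randomized algorithm does better, even on bipartite graphs, and a deterministic algorithm approaches $\Gamma$ on all graphs.

The lower bound adapts the reflected random walks with which Assadi, Jiang and Xiang settled edge arrivals. They pair the maxima of two walks. We pair the maximum of one walk with the starting point of another.

The method also closes two other gaps. Preemption does not help in fractional online matching with vertex arrivals, and $2-\sqrt2$ is the optimal ratio for two-pass algorithms whose first pass is greedy.

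## 1 Introduction

A semi-streaming algorithm [FKM+05] reads an $n$-vertex graph as a stream and has $n\cdot\mathrm{polylog}(n)$ bits of memory. We study **single-pass** algorithms for **maximum matching** under **vertex arrivals**: the vertices appear in adversarial order, and each brings the list of its edges to the vertices before it.

The two neighboring models are understood. If the graph is bipartite and one side is present from the start, the optimal ratio is $1-1/e$ [GKK12, Kap13]. If edges arrive in arbitrary order, it is $1/2$, by the recent breakthrough of Assadi, Jiang and Xiang [AJX26b].

The case in which all vertices arrive has been studied mainly online. Wang and Wong [WW15] gave a fractional algorithm with ratio $0.526$, and Gamlath et al. [GKM+19] gave an integral one that beats $1/2$ by a constant. Tang [Tan26] recently showed that $0.526$ is optimal for fractional algorithms whose decisions are irrevocable.

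A streaming algorithm is much less constrained, since it can hold many conflicting edges and choose among them at the end. To our knowledge, the best streaming hardness stated for vertex arrivals is still $1-1/e\approx0.632$. The edge-arrival bounds of $0.590$ [Kap21] and $0.558$ [AJX26a] would leave a gap even if they carried over, and the bound of $1/2$ is false in this model. Can memory and hindsight beat the ratio of Wang and Wong?

We show that they cannot. Let $k=1.1996\ldots$ be the positive solution of $k\tanh k=1$, and put
$$\beta:=1+\tfrac e2\sqrt{k^2-1}=1.9007\ldots,\qquad \Gamma:=1/\beta=0.5261\ldots$$

> **Theorem 1.** Fix $\delta>0$, and consider single-pass algorithms for maximum matching under vertex arrivals.
>
> 1. A randomized algorithm that outputs a $(\Gamma+\delta)$-approximate matching with constant probability needs $n^{1+\Omega(1/\log\log n)}$ bits, even on bipartite graphs.
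> 2. A deterministic algorithm outputs a $(\Gamma-\delta)$-approximate matching of any graph using $O(\delta^{-2}n\log n)$ bits.

Part 1 is the main result. Part 2 is proved in Appendix A by modifying the algorithm of [WW15] so that its output can be rounded in non-bipartite graphs.

### 1.1 Blueprints for Vertex Arrivals

Assadi, Jiang and Xiang [AJX26a] reduced edge-arrival lower bounds to the design of constant-size objects called *blueprints*. We use a variant that has the walks of [AJX26b] built in and records when each vertex appears.

**Definition 1.1.** A **blueprint** $\mathbb G$ has integer parameters $m,P\ge1$ and a finite set $\mathcal T$ of types. Each type $\tau$ has a *start* $i_\tau\in\{0,\dots,m\}$ and a *release time* $r_\tau\in[P]$.

- **Vertices.** For each $\tau\in\mathcal T$ and $z\in\{\pm1\}^P$ there are vertices $\mathbb L(\tau,z)$ and $\mathbb R(\tau,z)$.
- **Walks.** Each vertex has a walk $w_1,\dots,w_{P+1}$, with $w_t=i_\tau$ for $t\le r_\tau$. For $t\ge r_\tau$, the walk stays put if $w_t\in\{0,m\}$. Otherwise $w_{t+1}=w_t+z_t$ on the left side and $w_{t+1}=w_t-z_t$ on the right side.
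- **Edges.** The edge set $\mathbb E$ is a nonempty matching between the sides. An edge $(v,v')$ with types $\tau,\tau'$ carries a *time* $t\in[P]$ such that
$$t\ge\max(r_\tau,r_{\tau'})\qquad\text{and}\qquad w_t(v)+w_t(v')\ge m .$$

A vertex **survives** if $w_{P+1}\ne0$. With $\mathbb S$ the set of survivors, $\mathrm{cost}(\mathbb G):=|\mathbb S|/|\mathbb E|$. The blueprint is **prompt** if every edge has time exactly $\max(r_\tau,r_{\tau'})$.

Promptness is the vertex-arrival constraint: an edge appears together with its later endpoint. Part 1 of Theorem 1 follows from the next two statements.

**Theorem 2.** Let $\mathbb G$ be a prompt blueprint and let $\delta>0$. There is $\kappa>0$ such that the following holds as $n\to\infty$. For every single-pass algorithm with $n^{1+\kappa/\log\log n}$ bits, there is a bipartite $n$-vertex vertex-arrival stream on which it achieves ratio $\mathrm{cost}(\mathbb G)+\delta$ with probability $o(1)$.

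**Theorem 3.** For every $\delta>0$ there is a prompt blueprint of cost at most $\Gamma+\delta$.

Theorem 2 follows the outline of [AJX26a]: a gadget, a product, and a bound on what the algorithm can remember. Their theorem is stated for edge arrivals, so we give a full proof. Theorem 3 is the main technical step.

### 1.2 The Construction at a High Level

**The idea of [AJX26b].** Think of $w_t/m$ as the probability, at time $t$, that a vertex will end up in a vertex cover. Suppose two walks have positions summing to $m$ and from then on take opposite steps. Then one of them survives. So an edge between two such vertices looks covered when it arrives, and it can be hidden among many edges that really are covered.

A vertex is most useful when its walk is at its maximum. The construction of [AJX26b] makes the distribution of maxima symmetric, matches maximum $j$ to maximum $m-j$, and uses random delays to align the times.

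**Starts against maxima.** Under vertex arrivals, the later endpoint of an edge has not yet moved, so it can offer only its start. Each vertex therefore has two possible roles. It can be matched on arrival, offering its start, or later, offering its maximum. We give it the second role when its maximum exceeds a threshold that depends on its start.

**Balancing the roles.** After rescaling to $[0,1]$, the vertices that offer maximum $a$ must be as numerous as those that offer start $1-a$, for every $a$. We take the thresholds from the differential equation behind the algorithm of [WW15]. The balance condition then becomes the linearization of that equation in its free parameter. It has a suitable solution at the parameter that optimizes the algorithm, which is why the two bounds meet.

**Timing.** The random delays of [AJX26b] now serve as arrival times. They spread both roles evenly over the stream.

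### 1.3 Further Corollaries

**Online matching with preemption.** Here the algorithm maintains a fractional matching. When a vertex arrives, the algorithm may put weight on the new edges and lower the weight of old ones. Randomized integral algorithms that may discard edges are a special case.

**Corollary 1.2.** Under vertex arrivals, no online algorithm with preemption has competitive ratio greater than $\Gamma$, even on bipartite graphs.

By [WW15], this is tight for fractional algorithms. It extends the theorem of [Tan26] to preemptive algorithms. We do not determine the integral online ratio.

**Two passes with a greedy first pass.** Return to edge arrivals. Call a two-pass algorithm *greedy-first* if its first pass computes the greedy maximal matching and retains nothing else. Konrad [Kon18] gave such an algorithm for bipartite graphs with ratio approaching $2-\sqrt2\approx0.586$. Konrad and Naidu [KN21] proved that the class cannot beat $2/3$. We close this gap.

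**Corollary 1.3.** For fixed $\delta>0$, a greedy-first algorithm that achieves ratio $2-\sqrt2+\delta$ on bipartite graphs with constant probability needs $n^{1+\Omega(1/\log\log n)}$ bits.

## 2 Preliminaries

**Notation.** We write $[n]=\{1,\dots,n\}$, and $\mu(G)$ for the maximum matching size of $G$. A streaming algorithm produces its output from its final memory state. It succeeds only if the output is a matching of the input graph.

**Gambler's ruin.** We use the following standard fact [LP17, Section 2.1].

**Fact 2.1.** Consider the simple random walk on $\{0,\dots,m\}$ that starts at $i\ge1$ and is absorbed at $0$ and $m$. It reaches $j\in\{i,\dots,m\}$ with probability $i/j$, and its expected duration is at most $m^2$.

Consequently, its maximum has the law of $\min(m,\lfloor i/\xi\rfloor)$ for $\xi$ uniform in $(0,1]$.

The next claim is the reflection argument of [AJX26b].

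**Claim 2.2.** Let $v=\mathbb L(\tau,z)$, $v'=\mathbb R(\tau',z')$ and $t\ge\max(r_\tau,r_{\tau'})$. If $w_t(v)+w_t(v')\ge m$ and $z_s=z'_s$ for all $s\ge t$, then $v$ or $v'$ survives.

*Proof.* We show that the sum of the positions remains at least $m$. If neither walk is absorbed, the two steps cancel. If one is at $m$, it stays there. If one is at $0$, the other must be at $m$. ∎

**The function of Wang and Wong.** Put $c:=(k^2-1)/4$ and $p(s):=c+s(1-s)$. For $s\in[0,1]$, define
$$u(s):=\frac{\sqrt c}{e}\exp\Big(\int_0^s\frac{1-r}{p(r)}\,dr\Big).$$
Up to a change of variable, this is the function used in [WW15].

**Claim 2.3.** We have $\int_0^1 1/p=4$ and $\int_0^1 1/p^2=2/c$. Moreover,
$$u(s)\,u(1-s)=p(s),\qquad u'(s)=\frac{1-s}{u(1-s)},\qquad u''(s)=-\frac{c}{p(s)\,u(1-s)}.\tag{1}$$
In particular, $u$ is increasing and concave, with $u(1)=\beta-1$, $u(0)>0.1$ and $u'(0)<2$.

*Proof.* Since $p(s)=k^2/4-(s-\frac12)^2$ and $\tanh k=1/k$, we have $\int_0^1 1/p=\frac4k\operatorname{artanh}\frac1k=4$. Next,
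$$\Big(\frac{s-1/2}{p}\Big)'=\frac{k^2}{2p^2}-\frac1p .$$
Integrating gives $\frac1c=\frac{k^2}2\int_0^1 1/p^2-4$. As $k^2=1+4c$, the second integral is $2/c$.

By the symmetry $p(s)=p(1-s)$, we have $\int_0^1(1-r)/p(r)\,dr=2$. Hence $u(1)=e\sqrt c=\beta-1$ and $u(0)u(1)=c$. The functions $u(s)u(1-s)$ and $p(s)$ therefore agree at $0$. Both have logarithmic derivative $(1-2s)/p(s)$, so they are equal.

The formula for $u'$ now follows from $u'=(1-s)u/p$. Differentiating it gives
$$u''(s)=\frac{-p(s)+s(1-s)}{p(s)\,u(1-s)},$$
which is the last identity in (1). Finally, $u(0)=0.121\ldots$ and $u'(0)=1/u(1)=1.11\ldots$ ∎

## 3 Random Walks Whose Maxima Mirror Their Starts

We first solve the balancing problem on the interval $[0,1]$, ignoring time.

**Definition 3.1.** Let $\nu$ be a finite nonzero measure on $[0,1]$. An *individual* is a pair $(y,\xi)\in[0,1]\times(0,1]$. Sets of individuals are given *mass* by the product of $\nu$ and Lebesgue measure. The individual has *start* $y$ and *maximum* $M:=\min(1,y/\xi)$.

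A **pairing** consists of $\nu$, disjoint measurable sets $\Omega_1,\Omega_2$ that together have full mass, and a measurable *level* $\lambda$ on their union with $0\le\lambda\le M$. We require that, for all $\theta\in[0,1]$,
$$\mathrm{mass}\{\omega\in\Omega_1:\lambda\ge\theta\}=\mathrm{mass}\{\omega\in\Omega_2:1-\lambda\ge\theta\}.\tag{2}$$
Taking $\theta=0$ shows that $\Omega_1$ and $\Omega_2$ have the same mass $V$. The **cost** of the pairing is $\frac1V\int y\,d\nu$. The pairing is **prompt** if $\lambda=y$ on $\Omega_2$.

**Lemma 3.2.** There is a prompt pairing of cost $\Gamma$.

### 3.1 Proof of Lemma 3.2

**Starts and thresholds.** For $s\in[0,1]$, let
$$y(s):=\frac{s}{s+u(s)},\qquad a(s):=1-y(1-s).$$
By (1), for $s>0$,
$$\frac1{a(s)}=1+u'(s),\qquad \frac1{y(s)}-\frac1{a(s)}=\frac{u(s)}s-u'(s)=\frac{c\,u(s)}{s\,p(s)}>0.\tag{3}$$
Thus $y(s)<a(s)$. Also $u(s)/s$ is strictly decreasing, so $y$ and $a$ are strictly increasing. Note that $y(0)=0$ and $a(1)=1$.

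**The measure.** Define
$$W(s):=\int_0^s\frac{r}{p(r)^2}\,dr,\qquad H(s):=u(1-s)\,W(s).$$
By symmetry and Claim 2.3, $W(1)=1/c$. It follows that
$$W(s)+W(1-s)=\frac1{p(s)},\tag{4}$$
because both sides equal $1/c$ at $s=0$ and have derivative $(2s-1)/p(s)^2$. Using (1) and (4),
$$H'(s)=\frac{s}{u(s)}\Big(\frac1{p(s)}-W(s)\Big)=\frac{s\,W(1-s)}{u(s)}\ge0.\tag{5}$$
Also $H(0)=0$ and $H(1)=u(0)/c=1/u(1)$.

Give $s\in(0,1]$ the density $H'(s)/y(s)$, which is bounded by (5). Let $\nu$ be the image of this measure under $s\mapsto y(s)$, plus an atom of mass $H(1)$ at $0$. Then $\int y\,d\nu=H(1)$.

An individual with start $y(s)$, $s>0$, goes into $\Omega_1$ if $M\ge a(s)$, and its level is $M$. Every other individual goes into $\Omega_2$, and its level is its start.

**The balance condition.** An individual with start $y$ has $M\ge\theta$ with probability $y/\theta$, for $0<y\le\theta\le1$. So at $\theta=a(s)$, the left side of (2) is
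$$\Phi(s)=\int_0^1\frac{H'(r)}{\max(a(r),a(s))}\,dr=\frac{H(s)}{a(s)}+\int_s^1\frac{H'(r)}{a(r)}\,dr .$$
The right side counts the individuals of $\Omega_2$ whose start is at most $y(1-s)$. By (3) and (5), it is
$$\Psi(s)=H(1)+\int_0^{1-s}H'(r)\Big(\frac1{y(r)}-\frac1{a(r)}\Big)dr=H(1)+\int_0^{1-s}\frac{c\,W(1-r)}{p(r)}\,dr .$$
We have $\Phi(1)=\Psi(1)=H(1)$. By (1) and (3),
$$\Phi'(s)=H(s)\,u''(s)=-\frac{c\,W(s)}{p(s)}=\Psi'(s).$$
This proves (2) for $\theta\in[a(0),1]$. For $\theta\le a(0)$, the two sides are the full masses $\Phi(0)$ and $\Psi(0)$, so (2) holds there too.

**The cost.** By (3), $V=\Phi(0)=H(1)+\int_0^1H'u'$. By (1) and (5),
$$H'(s)u'(s)=\frac{s(1-s)\,W(1-s)}{p(s)}.$$
Averaging this with its reflection and applying (4) gives
$$\int_0^1H'u'=\frac12\int_0^1\frac{s(1-s)}{p(s)^2}\,ds=\frac12\int_0^1\Big(\frac1p-\frac c{p^2}\Big)=\frac{4-2}{2}=1 .$$
The cost is therefore
$$\frac{H(1)}{H(1)+1}=\frac1{1+u(1)}=\Gamma.\qquad∎$$

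## 4 The Blueprint Construction

For an integer $m$, let $\iota(y):=\min(m,\lceil my\rceil+1)$. Theorem 3 follows from Lemma 3.2 and the next lemma.

**Lemma 4.1.** Fix a pairing of cost $\gamma$. For all large $m$, there is a blueprint with parameter $m$ and cost at most $\gamma+O(1/m)$ that has two further properties.

1. Each edge joins a vertex of start $\iota(y)$ to one of start $\iota(y')$, for some $(y,\xi)\in\Omega_1$ and $(y',\xi')\in\Omega_2$.
2. If the pairing is prompt, so is the blueprint.

### 4.1 Setup

Let $L=m^3$, $D=m^4$, $P=D+L$ and $K=m^2$. Put $\nu_i:=\nu(\iota^{-1}(i))$. For every $i\in[m]$ and $r\in[D]$, create $\lceil K\nu_i\rceil$ types with start $i$ and release time $r$.

We attach two pieces of randomness to each individual $(y,\xi)$.

- It gets an infinite sequence of $\pm1$ steps, sampled conditionally on the absorbed walk from $\iota(y)$ having maximum $\min(m,\lfloor\iota(y)/\xi\rfloor)$. By Fact 2.1, given $y$ alone, the steps are independent and uniform.
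- It gets an independent release time $r$, uniform in $[D]$.

The maximum of the walk is at least $mM$. This is clear if $\iota(y)=m$. Otherwise $\iota(y)/\xi\ge my/\xi+1$, so its floor is at least $my/\xi$.

Individuals are sorted into classes as follows.

- In $\Omega_1$, the *class* is $j=\lceil m\lambda\rceil$ and the *target* is $j$.
- In $\Omega_2$, the class is $j=\lceil m(1-\lambda)\rceil$ and the target is $m-j=\lfloor m\lambda\rfloor$.

By (2), each class has the same mass in $\Omega_1$ and $\Omega_2$. The maximum of the walk is an integer that is at least $m\lambda$, so it is at least the target. Let $\sigma\ge0$ be the number of steps until the walk is first at or above its target. Call $r+\sigma$ the *meeting time*.

An individual is *short* if its walk is absorbed within $L$ steps, in which case $\sigma\le L$. By Fact 2.1 and Markov's inequality, the individuals that are not short have mass at most $2V/m$.

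### 4.2 The Edges

Let $\alpha_{1,j}$ and $\alpha_{2,j}$ be the masses of the short individuals of class $j$ in $\Omega_1$ and $\Omega_2$. Fix $t$ with $L<t\le D$. For a short individual we have $t-\sigma\in[D]$, so its meeting time is $t$ with probability exactly $1/D$.

For each $j$ and each such $t$, we can therefore fractionally pair mass $\min(\alpha_{1,j},\alpha_{2,j})/D$ of $\Omega_1$ with the same mass of $\Omega_2$, using only individuals of class $j$ and meeting time $t$. The total paired mass from each of the two sets is
$$\frac{D-L}{D}\sum_j\min(\alpha_{1,j},\alpha_{2,j})\ge\Big(1-\frac1m\Big)\Big(V-\frac{2V}m\Big)\ge\Big(1-\frac3m\Big)V.$$

Now send each individual to a random left vertex $\mathbb L(\tau,z)$. The type $\tau$ is uniform among those with start $\iota(y)$ and release time $r$. The bits $z_r,\dots,z_P$ are the individual's first steps, and the earlier bits are uniform. Send it to a right vertex in the same way, with the steps negated. A vertex with start $i$ receives mass
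$$\frac{\nu_i}{\lceil K\nu_i\rceil\, D\,2^P}\le\frac1{KD2^P}.$$

Use the paired mass twice, once with $\Omega_1$ on the left and once with $\Omega_1$ on the right. After scaling by $KD2^P$, this gives a fractional matching of size at least $2KD2^P(1-3/m)V$.

Every pair in its support comes with a time $t$ at which both vertices have been released and their positions sum to at least $j+(m-j)=m$. The support is bipartite, so it contains an integral matching that is at least as large. Let $\mathbb E$ be this matching, with these times. Property 1 holds by construction.

If the pairing is prompt, an individual of $\Omega_2$ has target $\lfloor my\rfloor\le\iota(y)$, so $\sigma=0$. The time of each edge is then the release time of one endpoint, and it is at least that of the other. This is Property 2.

### 4.3 Cost Calculation

Every vertex has at least $L$ steps available. By Fact 2.1, a vertex of start $i$ with uniform $z$ survives with probability at most $i/m+1/m$. Since $\iota(y)\le my+2$,
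$$|\mathbb S|\le2D2^P\sum_{i=1}^m(K\nu_i+1)\frac{i+1}m\le2KD2^P\Big(\int y\,d\nu+\frac{6V+2}m\Big).$$
Dividing by $|\mathbb E|\ge2KD2^P(1-3/m)V$ gives cost at most $\gamma+O(1/m)$. This proves Lemma 4.1 and Theorem 3. ∎

## 5 From Blueprints to Streams

Fix a blueprint $\mathbb G$, not necessarily prompt, and a small constant $\eta>0$. Asymptotics refer to a parameter $\ell\to\infty$.

### 5.1 Setup

We use a version of the Ruzsa–Szemerédi gadget of Fischer et al. [FLN+02], which was brought to streaming in [GKK12].

Let $q=\lceil2/\eta\rceil$ and $T=\lfloor e^{\ell/(6q)}\rfloor$. By the Chernoff bound, two random words in $[q]^\ell$ agree in more than $\eta\ell$ places with probability at most $e^{-\ell/(3q)}$. So there are $T$ words of which no two agree in more than $\eta\ell$ places. Their indicator vectors $d_1,\dots,d_T\in\{0,1\}^{q\ell}$ satisfy
$$\langle d_i,d_i\rangle=\ell,\qquad 0\le\langle d_i,d_j\rangle\le\eta\ell\quad(i\ne j).$$

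Let $X=\mathbb Z_{2\ell}^{q\ell}$. For $x\in X$, set $\chi_j(x)=1$ if $\langle x,d_j\rangle\bmod2\ell$ lies in $\{0,\dots,\ell-1\}$, and $\chi_j(x)=-1$ otherwise. Call $x$ *$j$-fragile* if $\langle x,d_j\rangle\bmod\ell$ is at least $\ell-\eta\ell$. Three properties are immediate.

- **(G1)** $\chi_j(x+d_j)=-\chi_j(x)$. In particular, $\chi_j$ is balanced.
- **(G2)** If $x$ is not $j$-fragile and $i\ne j$, then $\chi_j(x+d_i)=\chi_j(x)$.
- **(G3)** At most an $\eta$ fraction of $X$ is $j$-fragile.

### 5.2 The Hard Distribution

Each side of the input graph $G$ is a copy of $\mathcal T\times X^P$, so $n=2|\mathcal T||X|^P$. Draw $j_1,\dots,j_P\in[T]$ independently and uniformly.

A vertex $(\tau,x^1,\dots,x^P)$ *lies over* the blueprint vertex on its side with type $\tau$ and bits $z_s=\chi_{j_s}(x^s)$. It inherits the walk of that vertex. Its position $w_t$ depends only on the vertex and on $j_1,\dots,j_{t-1}$. Exactly $N:=(|X|/2)^P$ vertices lie over each blueprint vertex, and $n/N$ is a constant independent of $\eta$.

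A left vertex $v=(\tau,x)$ and a right vertex $v'=(\tau',x')$ are *eligible at time $t$* if all of the following hold:

1. Some edge of $\mathbb E$ has left type $\tau$, right type $\tau'$ and time $t$.
2. $w_t(v)+w_t(v')\ge m$.
3. $x'^s-x^s\in\{0,d_1,\dots,d_T\}$ for every $s\ge t$.

A pair that is ever eligible is a **candidate**, and its *time* is the first time at which it is eligible. Every pair of vertices has an independent coin, which *keeps* it with probability $1-\eta$. The graph $G$ consists of the kept candidates, streamed in order of time. The stream up to the end of time $s$ does not depend on $j_s,\dots,j_P$.

If $\mathbb G$ is prompt, the time of every candidate is the larger release time of its endpoints. Ordering the vertices by release time, with ties broken in a fixed way, then makes this a vertex-arrival stream.

**Claim 5.1 (Large matching).** For every $j_1,\dots,j_P$, the candidates contain a matching of size $N|\mathbb E|$.

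*Proof.* Take an edge $(\mathbb L(\tau,z),\mathbb R(\tau',z'))$ of $\mathbb E$. For a vertex $(\tau,x)$ over its left endpoint, put $x'^s=x^s$ if $z_s=z'_s$, and $x'^s=x^s+d_{j_s}$ otherwise. By (G1), this is a bijection onto the vertices over the right endpoint. Each resulting pair is eligible at the time of the edge. Different edges of $\mathbb E$ use disjoint vertices. ∎

A candidate of time $t$ is **exposed at $s$** if $s\ge t$ and $x'^s-x^s=d_{j_s}$. Let $Z$ consist of the vertices over survivors, together with the left vertices for which some $x^s$ is $j_s$-fragile.

**Claim 5.2 (Small cover).** We have $|Z|\le N|\mathbb S|+P\eta n$. Every candidate that is not exposed at any $s$ has an endpoint in $Z$.

*Proof.* The size bound follows from (G3). Consider an unexposed candidate of time $t$ whose left endpoint is outside $Z$. By (G2), its endpoints have equal bits at every $s\ge t$. By Claim 2.2, one of them lies over a survivor. ∎

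### 5.3 Exposed Edges Are Forgotten

**Claim 5.3.** Fix $s\in[P]$ and a deterministic single-pass algorithm with at most $nT^{1/3}$ bits. With probability $1-o(1)$, its output either contains a non-edge or contains fewer than $\eta n$ candidates exposed at $s$.

*Proof.* Condition on all indices except $j_s$. This fixes the set of candidates of time at most $s$. Condition also on the coins of all pairs outside this set.

For $i\in[T]$, let $E_i$ consist of the candidates of time at most $s$ with $x'^s-x^s=d_i$. These sets are disjoint, and $E_{j_s}$ is the set of candidates exposed at $s$.

The memory state after time $s$ depends only on the remaining coins. The rest of the stream depends only on $j_s$, which is independent of those coins. For a state $\pi$ and an index $i$, let $O(\pi,i)$ be the part of the output that lies in $E_i$ when the run continues from $\pi$ with $j_s=i$. Each $O(\pi,i)$ is a fixed set.

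Call $i$ *good* if, for the state $\pi$ actually reached, $O(\pi,i)$ has at least $\eta n$ elements and all of them are kept. Let $h=\lceil\sqrt T\rceil$. If there are $h$ good indices, then for some state and some $h$ indices, a fixed set of at least $\eta nh$ pairs is entirely kept. By a union bound, this has probability at most
$$2^{nT^{1/3}}\,T^h\,(1-\eta)^{\eta nh}\le\exp\big(nT^{1/3}+h\ln T-\eta^2nh\big)=o(1).$$
Hence $j_s$ is good with probability at most $h/T+o(1)=o(1)$. ∎

*Proof of Theorem 2.* By averaging over random bits, it suffices to bound the success probability of a deterministic algorithm on this distribution.

By Claim 5.1 and Chebyshev's inequality, $\mu(G)\ge(1-2\eta)N|\mathbb E|$ with probability $1-o(1)$. By Claims 5.2 and 5.3, with probability $1-o(1)$ the output is invalid or has size at most $N|\mathbb S|+2P\eta n$. For small enough $\eta$, the ratio of these bounds is less than $\mathrm{cost}(\mathbb G)+\delta$.

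Finally, $\log n=\Theta(\ell\log\ell)$ and $\log T=\Theta(\ell)$, so $T=n^{\Omega(1/\log\log n)}$. Consecutive values of $\ell$ change $n$ by a factor $\ell^{O(1)}=T^{o(1)}$. Padding with isolated vertices therefore covers all large $n$. ∎

Theorems 2 and 3 together prove Part 1 of Theorem 1.

## 6 Proofs of the Corollaries

*Proof of Corollary 1.2.* Use the distribution of Section 5 with a blueprint from Theorem 3.

The fractional matching held after time $s$ is independent of $j_s$ and has total weight at most $n$. The sets $E_1,\dots,E_T$ from the proof of Claim 5.3 are disjoint, so its expected weight on $E_{j_s}$ is at most $n/T$. These weights cannot increase later.

By Claim 5.2, the expected final value is at most $N|\mathbb S|+P\eta n+Pn/T$. By Claim 5.1, the expectation of $\mu(G)$ is at least $(1-\eta)N|\mathbb E|$. The ratio of these bounds can be made smaller than $\Gamma+\delta$ for any $\delta>0$. ∎

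*Proof of Corollary 1.3.* Let $g=(1-1/\sqrt2)^2$, and let $\nu$ have unit atoms at $1/2$ and $g$.

Let $\Omega_1$ be the individuals with start $1/2$, with level $M=\min(1,\frac1{2\xi})$. Let $\Omega_2$ be those with start $g$, with level
$$\lambda(g,\xi)=1-\min\Big(1,\frac1{2(1-\xi)}\Big),$$
which we read as $0$ at $\xi=1$. The map $\xi\mapsto1-\xi$ gives (2). The requirement $\lambda\le M$ holds because, by the Cauchy–Schwarz inequality,
$$\frac1{2(1-\xi)}+\frac g\xi\ge\Big(\frac1{\sqrt2}+\sqrt g\Big)^2=1 .$$
This pairing has $V=1$ and cost $1/2+g=2-\sqrt2$.

Apply Lemma 4.1 with large $m$, followed by the construction of Section 5. Call a vertex *inner* if its start is $\iota(1/2)$. By Property 1, every candidate has exactly one inner endpoint.

Let $F$ be the matching that joins the left and right copies of $(\tau,x)$ for every inner vertex, and place $F$ at the front of the stream. The greedy pass returns exactly $F$, which is a fixed set. The second pass is thus a single-pass algorithm with a fixed initial state, and Claim 5.3 applies to it.

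The endpoints of an edge of $F$ have equal bits, equal release times, and starts summing to at least $m$. By Claim 2.2, one of them is in $Z$. So the calculation in the proof of Theorem 2 is unchanged, and the corollary follows. ∎

## Appendix A: Approaching $\Gamma$ in General Graphs

We prove Part 2 of Theorem 1. The algorithm is the water-filling rule of [WW15], restricted so that each edge raises a level by only one small unit. Adding weight to stored edges of an optimal matching, as we do in the analysis, is an idea familiar from matching sparsifiers [BS16, AB19].

**The algorithm.** Fix an integer $h>20$. Each vertex $v$ has a level $q_v\in\{0,\frac1h,\dots,1\}$. When $v$ arrives, let $n(\theta)$ count its earlier neighbors of level less than $\theta$, and let $d(\theta)=\lfloor h\,u(1-\theta)\rfloor$.

1. Choose the largest $\theta\in\{0,\frac1h,\dots,1\}$ with $n(\theta)\le d(\theta)$.
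2. Let $d'=n(1)$ if $\theta=1$. Otherwise let $d'=\min\big(d(\theta),\,n(\theta+\frac1h)\big)$.
3. Store the edges to the $d'$ neighbors of lowest level, and raise each of their levels by $1/h$.
4. Set $q_v=1-\theta$.

At the end, output a maximum matching of the stored graph $G'$. Each arrival stores fewer than $h$ edges, so $O(hn\log n)$ bits suffice.

The selected neighbors have level at most $\theta$ and less than $1$, and they include every neighbor of level less than $\theta$. Levels never decrease. Hence at the end,
$$q_v+q_{v'}\ge1\quad\text{for every edge }vv'\text{ that was not stored.}\tag{6}$$

**Weights.** Let $b(s)=s+u(s)$, which is concave. For the analysis, give weight $b'(\theta)/h\le3/h$ to each edge stored with threshold $\theta$. Recall from (1) that $b'(\theta)=1+(1-\theta)/u(1-\theta)$.

**Claim A.1.** The total weight is at least $(1-20/h)\sum_vq_v$. The weight at each vertex $v$ is at most $b(q_v)+2/h$.

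*Proof.* An arrival increases $\sum q_v$ by $d'/h+1-\theta$, and it adds weight
$$\frac{d'}h+(1-\theta)\,\frac{d'}{h\,u(1-\theta)}.\tag{7}$$
If $\theta=1$, these are equal. If $\theta<1$, the maximality of $\theta$ gives $n(\theta+\frac1h)>h\,u(1-\theta-\frac1h)$. Since $u'<2$, we get $d'\ge h\,u(1-\theta)-2$. Since $u>0.1$, the last fraction in (7) is at least $1-20/h$. This proves the first statement.

For the second, $d'\le h\,u(1-\theta)$ shows that (7) is at most $b(1-\theta)$. So on arrival, the weight at $v$ is at most $b(q_v)$. A later edge that raises the level of $v$ from $q$ to $q+\frac1h$ has threshold at least $q$. By concavity, its weight is at most
$$\frac{b'(q)}h\le b\big(q+\tfrac1h\big)-b(q)+\frac{b'(q)-b'(q+\frac1h)}h .$$
These bounds telescope, and $b'(0)-b'(1)<2$. ∎

**Rounding.** Let $M^*$ be a maximum matching of $G$. Add weight $\max(0,1-q_v-q_{v'})$ to each stored edge $vv'\in M^*$. By (6) and Claim A.1, the total weight is now at least $(1-20/h)\mu(G)$. The weight at $v$ is at most
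$$b(q_v)+1-q_v+\tfrac2h=1+u(q_v)+\tfrac2h\le\beta+\tfrac2h .$$
Dividing by $\beta+2/h$ gives a fractional matching $f$ of $G'$ in which every edge outside $M^*$ has weight at most $3/h$.

By Edmonds' theorem [Edm65], a fractional matching is a convex combination of matchings if, for every $j\ge1$, each set of $2j+1$ vertices spans weight at most $j$. Consider such a set under $f$.

- If $2j+1\le\sqrt h$, the set spans at most $j$ edges of $M^*$ and at most $j(2j+1)$ other edges. Its weight is at most $j(1+3/\sqrt h)$.
- If $2j+1>\sqrt h$, the degree constraints bound its weight by $j+\frac12\le j(1+3/\sqrt h)$.

So $f/(1+3/\sqrt h)$ is a convex combination of matchings of $G'$, and
$$\mu(G')\ge\frac{1-20/h}{(\beta+2/h)(1+3/\sqrt h)}\,\mu(G).$$
Taking $h=\Theta(\delta^{-2})$ completes the proof of Theorem 1. ∎
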